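\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hL}{\hat{\mathcal{L}}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\title{Non-Degeneracy and Symmetries of\\ Compact Cauchy Horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study smooth spacetimes, of any dimension, that contain a compact Cauchy horizon. In vacuum such a horizon is known to be a Killing horizon provided that it is \textit{non-degenerate}, that is, provided that one of its null generators is incomplete. Moncrief and Isenberg conjectured that degenerate compact Cauchy horizons do not exist in analytic (electro-)vacuum spacetimes. We prove this conjecture without analyticity, without any restriction on the orbits of the generators, and with the field equations replaced by the strong energy condition. A complete generator would be accompanied by a timelike curve of infinite length in a globally hyperbolic region of finite volume, and volume comparison forbids this.

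We then extend the construction of the horizon-generating Killing field from vacuum to the Einstein-Maxwell equations with a cosmological constant $\Lambda$. It follows that, for $\Lambda\le 0$, \textit{every} compact Cauchy horizon in a smooth vacuum or electrovacuum spacetime is a Killing horizon of non-zero surface gravity. For $\Lambda>0$ degenerate horizons do occur, and we obtain the Killing field for all of the non-degenerate ones.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \textit{strong cosmic censorship conjecture} asserts that the maximal Cauchy development of generic initial data cannot be extended. The Taub-NUT and Misner spacetimes, in which a globally hyperbolic region ends at a smooth, compact Cauchy horizon, show why the word `generic' is needed. In 1983 Moncrief and Isenberg \cite{MI83} proposed a reason for the rarity of such examples. A vacuum or electrovacuum spacetime with a compact Cauchy horizon should always possess a Killing field tangent to the horizon's null generators. They proved this for analytic metrics when all of the generators are closed \cite{MI83,IM85}.

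In a later paper \cite{MI20} they treated non-closed generators in four-dimensional, analytic, vacuum spacetimes under two further hypotheses. The horizon had to be \textit{non-ergodic}, so that no generator fills it densely, and \textit{non-degenerate}, so that some generator is incomplete. They conjectured that ergodic horizons arise only from the flat Kasner solution and that degenerate compact Cauchy horizons do not exist.

In vacuum, all of these hypotheses except non-degeneracy have since been removed. Larsson \cite{Larsson} and Minguzzi \cite{Min15} had shown that compact Cauchy horizons are smooth and totally geodesic under the null energy condition. Petersen and R\'acz \cite{Pet1,PR} constructed the Killing field on the globally hyperbolic side, for smooth vacuum metrics in any dimension, whenever the surface gravity can be normalized to a non-zero constant, and Petersen \cite{Pet2} continued it across the horizon. Reiris and Bustamante \cite{RB}, and then Gurriaran and Minguzzi \cite{GM}, proved that non-degeneracy suffices for this normalization. Bustamante and Reiris \cite{BR} settled the ergodic conjecture for non-degenerate horizons. When a Maxwell field is present, the results for smooth metrics that we know of \cite{FRW,Racz} require closed generators in addition to non-degeneracy, and they are one-sided. The extension to matter fields is posed as a problem in \cite{PR}.

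The degenerate case has remained open. The closest result is that of Hounnonkpe and Minguzzi \cite{HM}, who showed that a degenerate compact horizon carries a smooth null tangent field of zero surface gravity. This neither excludes such horizons nor provides them with a Killing field.

In this paper we show that \textit{the strong energy condition forces every generator of a compact Cauchy horizon to be incomplete} (Theorem~\ref{thm:one}). In vacuum this combines with the work just cited to prove the conjecture of Moncrief and Isenberg with no supplementary hypothesis. We go on to prove the conjecture in its electrovacuum form, for smooth metrics, in every dimension and with any cosmological constant $\Lambda\le0$ (Theorem~\ref{thm:two}).

Degenerate compact null hypersurfaces occur even in flat spacetimes, so a proof of non-degeneracy has to use the globally hyperbolic region. Our argument takes place there and has two steps. First we push a generator into that region to obtain a timelike curve. Deformations of this kind go back to Hawking and Ellis \cite[Lemma 8.5.5]{HE}, and our displacement function is essentially that of Krasnikov \cite{Kras} (see also \cite{Min14,MinF}). Those authors used it to prove that the generators of a compact future horizon are \textit{past} complete. We apply it towards the \textit{future} and find that the proper time along the deformed curve grows at least like the logarithm of the generator's affine parameter. Secondly we note that the region in question has finite volume, and that under the strong energy condition this rules out timelike curves of infinite length. This second step is the Lorentzian counterpart of the theorem of Calabi and Yau \cite{Yau} on the infinite volume of complete, non-compact manifolds of non-negative Ricci curvature, and we adapt its familiar proof by relative volume comparison \cite{CGT}. Related volume estimates, for future complete cosmologies, appear in \cite{MinV}. Without a curvature condition, finite volume and incompleteness are independent \cite{GH}.

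The construction of the Killing field follows an established plan. We solve Killing's equation to infinite order on the horizon by induction, as in \cite{MI83,MI20}, using the gauge and the maximum principle of \cite{Pet1,PR}. We then apply unique continuation to a system of the type introduced by Ionescu and Klainerman \cite{IK} (see \cite{Giorgi} for an electrovacuum version), as Petersen did in vacuum \cite{Pet2}. What is new in this part is the inclusion of the Maxwell field and of $\Lambda$ for arbitrary orbits. We give all of the steps, including a short proof, in the Appendix, of the Carleman estimate that is needed.

The restriction $\Lambda\le0$ is sharp for non-degeneracy, as an example at the end of Section~\ref{sec:killing} shows. We do not decide whether degenerate horizons with $\Lambda>0$ must be Killing horizons.

\section{Geometry of a Neighborhood of the Horizon}
\label{sec:geometry}

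\subsection{Assumptions and Known Results}
\label{sub:assumptions}

Throughout, $(M,g)$ is a smooth, connected, time-oriented Lorentzian manifold of dimension $n+1\ge2$ and signature $(-,+,\dots,+)$. We assume that it obeys the null energy condition, $\Ric(v,v)\ge0$ for all null $v$. By the \textit{strong energy condition} we mean the same inequality for all timelike $v$. We write $\Box=\nabla^\alpha\nabla_\alpha$ and $R(V,V')=[\nabla_V,\nabla_{V'}]-\nabla_{[V,V']}$.

Let $S$ be a \textit{partial Cauchy hypersurface}, by which we mean a connected, acausal topological hypersurface that is closed as a subset of $M$. We assume that its future Cauchy horizon
\begin{equation}
N=H^+(S)=\overline{D^+(S)}\setminus I^-(D^+(S))
\end{equation}
is non-empty and compact. Past horizons are handled by reversing the time orientation. We use the following standard facts \cite[Chap.~14]{ONeill}. The development $D(S)$ is open and globally hyperbolic, with Cauchy hypersurface $S$. The horizon $N$ is an achronal topological hypersurface disjoint from $D(S)$. One has $\partial D^+(S)=S\cup N$ and $I^+(S)\cap I^-(N)\subset D^+(S)$. Finally, every past-inextendible timelike curve from a point of $\overline{D^+(S)}$ meets $S$.

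The generators of $N$ are always past complete \cite{HE,Min14,Kras}. We call $N$ \textit{non-degenerate} if one of them is future incomplete, and \textit{degenerate} otherwise. We take three results about horizons from the literature, each valid under the assumptions above.
\begin{enumerate}
\item[(A)] $N$ is a smooth, totally geodesic null hypersurface \cite[Cor.~1.43]{Larsson}, \cite[Thm.~18]{Min15}.
\end{enumerate}
Thus, if $X$ is a smooth, future-directed null field tangent to $N$, there is a one-form $\omega_X$ on $N$ with $\nabla_VX=\omega_X(V)X$ for all $V\in TN$. In particular the flow of $X$ preserves the degenerate metric $g_0$ induced on $N$. The function $\kappa=\omega_X(X)$ is the \textit{surface gravity} of $X$.
\begin{enumerate}
\item[(B)] $d\omega_X(X,V)=\Ric(X,V)=0$ for all $V\in TN$ \cite[Lemma 3]{GM}, \cite[Sect.~1]{HM}.
\item[(C)] If $N$ is connected and non-degenerate, then $X$ can be chosen so that $\kappa=-1$ \cite{RB,GM}. That the null energy condition suffices here is shown in \cite[Sect.~1]{HM}.
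\end{enumerate}
We shall see that $N$ is always connected. The proof of incompleteness uses only the smoothness asserted in (A).

\subsection{Gaussian Null Collars}
\label{sub:collar}

Fix a field $X$ as above and a one-form $\theta$ on $N$ with $\theta(X)=1$. There is a unique null vector field $L$ along $N$ such that $g(L,V)=\theta(V)$ for all $V\in TN$. Since $g(L,X)=1$, it is transversal to $N$ and past-directed. For small $\epsilon$ the map $(t,p)\mapsto\exp_p(tL)$ identifies $(-\epsilon,\epsilon)\times N$ with a relatively compact neighborhood $\U_\epsilon\subset I^+(S)$ of $N$. We write $\U^\pm_\epsilon$ for the halves on which $\pm t>0$. We set $L=\partial_t$ throughout $\U_\epsilon$, and we extend $X$ and $\theta$ by means of the product structure.

The field $L$ is null and geodesic. If $V$ commutes with $L$ then $L\,g(L,V)=g(L,\nabla_VL)=0$. Hence $g(L,\cdot)=\theta$ everywhere, and
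\begin{equation}\label{eq:metric}
g=dt\otimes\theta+\theta\otimes dt+g_t ,
\end{equation}
where $g_t$ is a smooth family of symmetric tensors on $N$. This is a global form of the gaussian null coordinates of \cite{MI83}. On $N$ we have $g(X,\cdot)=dt$ and
\[
L\,g(X,X)=2g(\nabla_XL,X)=-2g(L,\nabla_XX)=-2\kappa ,
\]
so that, uniformly on $N$,
\begin{equation}\label{eq:XX}
g(X,X)=-2\kappa t+O(t^2).
\end{equation}

\subsection{Compactness of the Future Development}
\label{sub:compact}

Let $\psi_s$ be the flow of a complete, future-directed timelike vector field on $M$. For each $p\in N$ there is exactly one $\sigma(p)>0$ such that $\pi(p):=\psi_{-\sigma(p)}(p)$ lies in $S$. The inequalities $s<\sigma(p)$ and $s>\sigma(p)$ are equivalent to the open conditions $\psi_{-s}(p)\in I^+(S)$ and $\psi_{-s}(p)\in I^-(S)$, so $\sigma$ and $\pi$ are continuous. Since $N$ is achronal, $\pi$ is injective. Its image is compact, and it is open by invariance of domain. Therefore $\pi:N\to S$ is a homeomorphism, $S$ is compact and $N$ is connected.

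The points $\psi_{-s}(p)$ with $0<s\le\sigma(p)$ belong to $D^+(S)$. Conversely, every point of $D^+(S)$ has the form $\psi_s(\pi(p))$ with $s\ge0$, and here $s<\sigma(p)$ because $D^+(S)$ meets neither $N$ nor $I^+(N)$. It follows that
\begin{equation}\label{eq:compact}
D^+(S)\cup N=\{\psi_{-s}(p)\mid p\in N,\ 0\le s\le\sigma(p)\}\quad\text{is compact.}
\end{equation}
Each half of the collar is connected and misses $\partial D^+(S)$, and the flow $\psi$ crosses $N$ in the direction of decreasing $t$. Thus $\U_\epsilon\cap D(S)=\U^+_\epsilon$.

By \cite{BS}, $D(S)$ splits as a product $\mathbb R\times\Sigma$, where the first coordinate $\tau$ is a smooth time function whose level sets are spacelike Cauchy hypersurfaces. These are homeomorphic to $S$, so $\tau$ is proper. By (\ref{eq:compact}) the set $D^+(S)\setminus\U_\epsilon$, which contains $S$, is compact. Let $\tau_0$ be the maximum of $\tau$ on it, and put
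\begin{equation}
\Omega=\{x\in D(S)\mid\tau(x)>\tau_0\}.
\end{equation}
On $D^-(S)$ we have $\tau\le\max_S\tau\le\tau_0$, and so $\Omega\subset\U^+_\epsilon$. Moreover $D^+(S)\setminus\Omega$ lies in the compact set $\tau^{-1}([\min_S\tau,\tau_0])$, which is disjoint from $N$. Hence, for some $\epsilon'>0$,
\begin{equation}\label{eq:sandwich}
\U^+_{\epsilon'}\subset\Omega\subset\U^+_\epsilon .
\end{equation}
The region $\Omega$ is itself globally hyperbolic, with the level sets of $\tau$ as Cauchy hypersurfaces. It has \textit{finite volume}, since its closure in $M$ is compact. Such a region exists for every sufficiently small $\epsilon$.

\section{Complete Generators and Long Timelike Curves}
\label{sec:long}

Let $x(s)$, $s\ge0$, be an integral curve of $X$ in $N$, and write $\kappa(s)=\kappa(x(s))$. An affine parameter along this generator is
\begin{equation}
\eta(s)=\int_0^s\exp\Big(\int_0^{s'}\kappa(s'')\,ds''\Big)ds' .
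\end{equation}
It satisfies $\eta''=\kappa\eta'$, $\eta(0)=0$ and $\eta'(0)=1$. The generator is future complete precisely when $\eta(s)\to\infty$ as $s\to\infty$.

By compactness and Eq.~(\ref{eq:XX}) there are constants $b,c>0$ such that
\begin{equation}\label{eq:bc}
\kappa\le b\ \text{ on }N,\qquad g(X,X)\le-2\kappa t+ct^2\ \text{ on }\U^+_{\epsilon'} .
\end{equation}
Choose $a\ge c$ so large that $b/a<\epsilon'$, and define
\begin{equation}\label{eq:curve}
\gamma(s)=(t(s),x(s)),\qquad t(s)=\frac1a\,\frac{b\,\eta'(s)}{1+b\,\eta(s)} .
\end{equation}
Integrating $\eta''\le b\eta'$ gives $\eta'\le1+b\eta$. Hence $0<t(s)\le b/a$, and $\gamma$ stays in $\U^+_{\epsilon'}\subset\Omega$ for all $s\ge0$. Differentiating (\ref{eq:curve}) we get
\begin{equation}
t'=\kappa t-at^2 .
\end{equation}
The tangent to $\gamma$ is $\gamma'=t'L+X$. By (\ref{eq:metric}) and (\ref{eq:bc}),
\begin{equation}
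g(\gamma',\gamma')=2t'+g(X,X)\le(c-2a)t^2\le-at^2 .
\end{equation}
So $\gamma$ is timelike, and it is future-directed because $g(\gamma',L)=1$. Its proper time satisfies
\begin{equation}\label{eq:length}
\mathrm{length}\big(\gamma|_{[0,s]}\big)\ge\sqrt a\int_0^st(s')\,ds'=\frac1{\sqrt a}\,\ln\big(1+b\,\eta(s)\big).
\end{equation}
Thus, \textit{if any one generator of $N$ is future complete, then $\Omega$ contains a future-directed timelike curve $\gamma:[0,\infty)\to\Omega$ of infinite length.} No comparison between different generators was needed, which is why the structure of their orbits plays no role.

\section{Volume Comparison and Non-Degeneracy}
\label{sec:volume}

Assume now that the strong energy condition holds at the points of $D^+(S)$ near $N$, and take $\epsilon$ so small that it holds on $\Omega$. We shall show that $\Omega$ cannot contain a curve $\gamma$ of the kind just described. In this section all causal notions refer to the spacetime $(\Omega,g)$. Since it is globally hyperbolic, its Lorentzian distance $d$ is finite and continuous.

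Suppose that $\gamma$ exists. Fix a compact set $Q\subset I^-(\gamma(0))$ of positive volume, and let
\begin{equation}
\delta=\max_{Q\times Q}d<\infty .
\end{equation}
Given any $\rho>0$, let $p$ be the point reached by $\gamma$ after proper time $\rho$. Then $d(x,p)\ge\rho$ for all $x\in Q$.

We use geodesic polar coordinates on the past of $p$. Let $\mathbb H$ be the hyperboloid of past-directed unit timelike vectors at $p$, with its natural measure $dv$. For $v\in\mathbb H$ let $s_*(v)$ be the supremum of those $s$ for which $\exp_p(sv)$ is defined in $\Omega$ and $d(\exp_p(sv),p)=s$. In a globally hyperbolic spacetime the map $(s,v)\mapsto\exp_p(sv)$ is a diffeomorphism from $\{0<s<s_*(v)\}$ onto an open subset of $I^-(p)$. The complement of this subset is the timelike cut locus, which has measure zero \cite[Chap.~9]{BEE}, \cite{ES}. No completeness is required for this.

Write the volume element in these coordinates as $J(s,v)\,ds\,dv$. Then $\vartheta=\partial_s\ln J$ is the expansion of the irrotational congruence of geodesics issuing from $p$. The Raychaudhuri equation and the strong energy condition give $\partial_s\vartheta+\vartheta^2/n\le0$, which says that $J^{1/n}$ is concave in $s$. Since $J\to0$ as $s\to0$, it follows that
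\begin{equation}\label{eq:bishop}
J(s,v)/s^n\quad\text{is non-increasing on }(0,s_*(v)).
\end{equation}

Let $I_v$ be the set of $s\in(0,s_*(v))$ for which $\exp_p(sv)\in Q$. Suppose that it is non-empty, and put $s_0=\inf I_v$. Each $s\in I_v$ is the distance from a point of $Q$ to $p$, so $s_0\ge\rho$. Any two elements of $I_v$ differ by the length of a timelike segment joining two points of $Q$, so $I_v\subset[s_0,s_0+\delta]$. From (\ref{eq:bishop}) we obtain
\begin{equation}
\int_{I_v}J\,ds\le\frac{J(s_0,v)}{s_0^n}\,\frac{(s_0+\delta)^{n+1}-s_0^{n+1}}{n+1},
\qquad
\int_0^{s_0}J\,ds\ge\frac{J(s_0,v)}{s_0^n}\,\frac{s_0^{n+1}}{n+1},
\end{equation}
and therefore
\begin{equation}
\int_{I_v}J\,ds\le\Big[\Big(1+\frac\delta\rho\Big)^{n+1}-1\Big]\int_0^{s_*(v)}J\,ds .
\end{equation}
This holds trivially when $I_v$ is empty. Integrating over $\mathbb H$ gives
\begin{equation}\label{eq:CY}
\vol(Q)\le\Big[\Big(1+\frac\delta\rho\Big)^{n+1}-1\Big]\vol(\Omega).
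\end{equation}
Here $\vol(\Omega)$ is finite and neither $Q$ nor $\delta$ depends on $\rho$. Letting $\rho\to\infty$ we get $\vol(Q)=0$, a contradiction.

By Section~\ref{sec:long}, then, no generator of $N$ is future complete, and result (C) becomes applicable. This establishes our first theorem.

\begin{theorem}\label{thm:one}
Let $(M,g)$ be a smooth spacetime of dimension $n+1\ge2$ obeying the null energy condition, and let $S$ be a partial Cauchy hypersurface whose future Cauchy horizon $N$ is non-empty and compact. Suppose that $\Ric(v,v)\ge0$ for all timelike vectors $v$ at the points of $D^+(S)$ in some neighborhood of $N$. Then every null generator of $N$ is future incomplete, and $N$ carries a smooth, future-directed null tangent field $K$ with $\nabla_KK=-K$.

In particular, a smooth spacetime that obeys the strong energy condition contains no degenerate compact Cauchy horizon.
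\end{theorem}

\section{A Candidate Vector Field for the Einstein-Maxwell Equations}
\label{sec:candidate}

From now on let $n\ge2$, let $F$ be a smooth two-form on $M$, possibly zero, and suppose that the Einstein-Maxwell equations
\begin{equation}\label{eq:EM}
R_{\alpha\beta}=2F_{\alpha\gamma}F_\beta{}^\gamma+\frac{2\Lambda-F_{\gamma\delta}F^{\gamma\delta}}{n-1}\,g_{\alpha\beta},
\qquad dF=0,\qquad\nabla^\alpha F_{\alpha\beta}=0
\end{equation}
hold on $D(S)$. By continuity they then hold to all orders on $N$. In any orthonormal frame with timelike member $e_0$,
\begin{equation}
(n-1)R_{00}=2(n-2)\sum_iF_{0i}^2+\sum_{i,j}F_{ij}^2-2\Lambda .
\end{equation}
If $\Lambda\le0$, Theorem~\ref{thm:one} therefore shows that $N$ is non-degenerate. If $\Lambda>0$ we \textit{assume} that it is. In either case we have a field $K$ on $N$ with $\nabla_KK=-K$.

\subsection{Invariance of the Horizon Data}
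\label{sub:data}

Following \cite{Pet1,PR}, we build the collar of Section~\ref{sub:collar} from $X=K$ and $\theta=-\omega_K$. Our candidate for the Killing field is the extension $W$ of $K$ determined by $[L,W]=0$. On $N$ we have
\begin{equation}\label{eq:K}
\nabla_VK=-\theta(V)K\quad(V\in TN),\qquad\Lie_Kg_0=0,\qquad\Lie_K\theta=0 ,
\end{equation}
where the last equation follows from (B) and $\theta(K)=1$.

On the collar define
\begin{equation}
Z=\nabla t,\qquad q=g(Z,Z),\qquad H=\nabla dt,\qquad E=\ker dt\cap\ker\theta .
\end{equation}
Since $g(L,Z)=1$ and $g(L,L)=0$, the vectors $L$ and $Z$ span a Lorentzian plane. Its orthogonal complement is $E$, which is therefore spacelike. If $\{e_a\}$ is a local orthonormal frame of $E$, then
\begin{equation}\label{eq:inverse}
g^{-1}=L\otimes Z+Z\otimes L-q\,L\otimes L+\textstyle\sum_ae_a\otimes e_a .
\end{equation}
On $N$ we have $Z=K$, so $H(V,\cdot)=-\theta(V)\,dt$ for $V\in TN$. Also $H(L,L)=0$, because $L$ is geodesic. Since $dq=2H(Z,\cdot)$, we conclude that
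\begin{equation}\label{eq:hess}
H|_N=-(dt\otimes\theta+\theta\otimes dt),\qquad\Box t=-2+O(t),\qquad q=-2t+O(t^2).
\end{equation}

If $V$ is a section of $E$ over $N$, then (\ref{eq:K}) shows that $\nabla_KV=[K,V]$ is again a section of $E$. Thus parallel transport along the generators preserves $E$ and its positive definite metric. This gives the maximum principle of \cite{PR}: \textit{if $\zeta$ is a smooth covariant tensor field along $N$ and $m\ne0$, then}
\begin{equation}\label{eq:max}
(\nabla_K\zeta-m\zeta)|_E=0\quad\Longrightarrow\quad\zeta|_E=0 .
\end{equation}
Indeed, the squared norm of $\zeta|_E$ satisfies $K|\zeta|_E^2=2m|\zeta|_E^2$, so it vanishes at a point of $N$ where it is largest.

We want to show that
\begin{equation}
h=\Lie_Wg,\qquad f=\Lie_WF
\end{equation}
vanish to infinite order on $N$. By (\ref{eq:metric}) and (\ref{eq:K}) we have $h=\Lie_Kg_t$. Hence $h(L,\cdot)=0$ everywhere and $h=0$ on $N$. Furthermore, for $V$ tangent to $N$ we have, at $t=0$,
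\begin{equation}
\begin{split}
g(\nabla_VL,K)&=-g(L,\nabla_VK)=\theta(V),\\
g(\nabla_KL,V)&=K\theta(V)-\theta([K,V])-\theta(\nabla_VK)=\theta(V).
\end{split}
\end{equation}
Their sum is $(\partial_tg_t)(K,V)$. Since $\theta$ is invariant under $K$, it follows that $(\partial_th)(K,\cdot)=0$ on $N$.

As for the Maxwell field, (B) and (\ref{eq:EM}) show that $F(K,\cdot)$ has zero norm on $N$. This covector also annihilates $K$, so
\begin{equation}\label{eq:nu}
F(K,\cdot)=\nu\,dt\quad\text{on }N
\end{equation}
for some function $\nu$. Differentiating along $V\in TN$ and using (\ref{eq:K}) and (\ref{eq:hess}), we get $(\nabla_VF)(K,\cdot)=(V\nu)\,dt$. By (\ref{eq:inverse}), the equation $K^\beta\nabla^\alpha F_{\alpha\beta}=0$ now reduces to $K\nu=0$. Hence $f(K,L)=0$ on $N$. The pull-back of $F$ to $N$ is closed and is annihilated by $K$, so the pull-back of $f$ to $N$ vanishes as well.

\subsection{The Inductive Argument}
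\label{sub:induction}

We have just verified the case $m=1$ of the following statement, in which $k$ and $\phi$ are smooth tensor fields on the collar and $\xi$ is a one-form along $N$:
\begin{equation}\label{eq:Hm}
\begin{aligned}
h&=t^mk,&&\text{with }k(K,\cdot)=0\text{ on }N,\\
f&=t^{m-1}\phi,&&\text{with }\phi=dt\wedge\xi\text{ and }\xi(K)=0\text{ on }N.
\end{aligned}
\end{equation}
Assume (\ref{eq:Hm}) for some $m\ge1$. We shall deduce it for $m+1$.

Let $\ell(\cdots)$ denote any expression that is linear and homogeneous in the listed arguments, with smooth coefficients. By the covariance of (\ref{eq:EM}), the Lie derivatives of $g$ and $F$ along any vector field satisfy the linearized equations
\begin{align}
&\nabla^\gamma\nabla_\alpha h_{\beta\gamma}+\nabla^\gamma\nabla_\beta h_{\alpha\gamma}-\Box h_{\alpha\beta}-\nabla_\alpha\nabla_\beta\tr h=\ell(h,f),\label{eq:linE}\\
&df=0,\label{eq:lind}\\
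&\nabla^\alpha f_{\alpha\beta}=\big(\nabla_\alpha h^{\alpha\gamma}-\tfrac12\nabla^\gamma\tr h\big)F_{\gamma\beta}+F^{\alpha\gamma}\nabla_\alpha h_{\gamma\beta}+h^{\alpha\gamma}\nabla_\alpha F_{\gamma\beta}.\label{eq:linM}
\end{align}
We expand these in powers of $t$ on the side $t\ge0$.

We begin with the Maxwell field. Substitute $\nabla h=mt^{m-1}dt\otimes k+O(t^m)$ into the right side of (\ref{eq:linM}). By (\ref{eq:nu}) and $k(K,\cdot)|_N=0$, the result is $-\frac m2t^{m-1}\nu\,(\tr k)\,dt+O(t^m)$. Hence
\begin{equation}\label{eq:divsmall}
(\dv f)(V)=O(t^m)\quad\text{for sections }V\text{ of }E .
\end{equation}
On the other hand we can compute this divergence from (\ref{eq:inverse}), using $df(L,Z,V)=0$ to eliminate the term $(\nabla_Lf)(Z,V)$. This gives
\begin{equation}\label{eq:divf}
(\dv f)(V)=(2\nabla_Zf-q\nabla_Lf)(L,V)-(\nabla_Vf)(L,Z)+\textstyle\sum_a(\nabla_{e_a}f)(e_a,V).
\end{equation}
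On $N$, for any $V'\in TN$, we have
\[
\nabla_{V'}\phi=dt\wedge\big(\nabla_{V'}\xi-\theta(V')\xi\big),\qquad(\nabla_{V'}\xi)(K)=0 .
\]
Since $V$ and the $e_a$ annihilate $t$, the last two terms of (\ref{eq:divf}) are therefore $O(t^m)$. Since $Zt=q=-2t+O(t^2)$ and $Lt=1$,
\[
2\nabla_Zf-q\nabla_Lf=2t^{m-1}\big(\nabla_Z\phi-(m-1)\phi\big)+O(t^m).
\]
Altogether,
\begin{equation}
(\dv f)(V)=2t^{m-1}(\nabla_K\xi-m\xi)(V)+O(t^m).
\end{equation}
Comparing with (\ref{eq:divsmall}) and applying (\ref{eq:max}), we find that $\xi|_E=0$. As $\xi(K)=0$, the form $\xi$ is a multiple of $dt$. Thus $\phi=0$ on $N$ and $f=O(t^m)$.

We turn to the metric. The right side of (\ref{eq:linE}) is now $O(t^m)$. Writing $t_\alpha=\nabla_\alpha t$, we have
\begin{equation}\label{eq:ddh}
\begin{split}
\nabla_\gamma\nabla_\alpha h={}&m(m-1)t^{m-2}\,t_\gamma t_\alpha\,k\\
&+mt^{m-1}\big(H_{\gamma\alpha}k+t_\gamma\nabla_\alpha k+t_\alpha\nabla_\gamma k\big)+O(t^m).
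\end{split}
\end{equation}
Evaluate (\ref{eq:linE}) on two sections $V,V'$ of $E$. For any such section we have $dt(V)=0$ and, on $N$,
\[
H(V,\cdot)=0,\qquad(\nabla_Vk)(K,\cdot)=\nabla_V\big(k(K,\cdot)\big)-k(\nabla_VK,\cdot)=0 .
\]
So the first, second and fourth terms on the left of (\ref{eq:linE}) contribute $O(t^m)$. For the third, (\ref{eq:ddh}) and (\ref{eq:hess}) give
\begin{equation}
\Box h=2mt^{m-1}(\nabla_Zk-mk)+O(t^m).
\end{equation}
Thus $(\nabla_Kk-mk)|_E=0$ on $N$, and $k|_E=0$ by (\ref{eq:max}). Since also $k(K,\cdot)=k(L,\cdot)=0$, the whole of $k$ vanishes on $N$.

We may now write $h=t^{m+1}k'$ and $f=t^m\phi'$, and it remains to check the algebraic conditions in (\ref{eq:Hm}). They follow from the terms of order $t^{m-1}$ in the three linearized equations, whose right sides are all $O(t^m)$. Equation (\ref{eq:linE}) yields
\begin{equation}
t_\alpha k'_{\beta\gamma}K^\gamma+t_\beta k'_{\alpha\gamma}K^\gamma-t_\alpha t_\beta\tr k'=0\quad\text{on }N.
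\end{equation}
Evaluating this on $L$ and $V\in TN$ gives $k'(K,V)=0$, and we already know that $k'(K,L)=0$. Equations (\ref{eq:lind}) and (\ref{eq:linM}) yield $dt\wedge\phi'=0$ and $\phi'(K,\cdot)=0$ on $N$. Hence $\phi'=dt\wedge\xi'$ with $\xi'(K)=0$.

This completes the induction. Calling a smooth field \textit{flat} if it vanishes on $N$ with all of its derivatives, we have shown that $\Lie_Wg$ and $\Lie_WF$ are flat.

\section{Existence of the Killing Field}
\label{sec:killing}

\subsection{A System of Wave and Transport Equations}
\label{sub:system}

To pass from flatness to vanishing we use a modified Lie derivative, as in \cite{IK}. Regard $\nabla W$ as the endomorphism $V\mapsto\nabla_VW$, and define an endomorphism field $A$ on the collar by
\begin{equation}\label{eq:A}
\nabla_LA=R(L,W),\qquad A|_N=\nabla W|_N .
\end{equation}
Since $h=0$ on $N$, both the initial value and the source are skew-adjoint, and so $A$ is skew-adjoint. Put
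\begin{equation}
B=\nabla W-A,\qquad P(V)=\nabla_VA-R(V,W),\qquad\hL=\nabla_W-A\,\cdot=\Lie_W+B\,\cdot\,,
\end{equation}
where a dot denotes the action of an endomorphism on tensors as a derivation. The operator $\hL$ is a derivation that commutes with contractions and annihilates $g$. The Ricci identity gives, for any tensor field $T$,
\begin{equation}\label{eq:comm}
\nabla_V(\hL T)-(\hL\nabla T)(V)=\nabla_{BV}T-P(V)\cdot T .
\end{equation}

Both $B$ and $P$ are flat. Indeed,
\[
\nabla_VB+P(V)=\nabla_V\nabla W-R(V,W)
\]
is the Lie derivative of the connection along $W$, which is linear in $\nabla h$ and hence flat. Since $P(L)=0$, this shows that $\nabla_LB$ is flat. As $B=0$ on $N$, $B$ is flat, and then so is $P$.

The first and second Bianchi identities give, respectively,
\begin{equation}
\begin{split}
(\nabla_VB)V'-(\nabla_{V'}B)V&=P(V')V-P(V)V',\\
(\nabla_VP)(V')-(\nabla_{V'}P)(V)&=(\hL R)(V,V')+R(BV,V')+R(V,BV').
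\end{split}
\end{equation}
Because $W$ commutes with the geodesic field $L$, it obeys the Jacobi equation $\nabla_L\nabla_LW=R(L,W)L$. By (\ref{eq:A}) this says that $\nabla_L(BL)=0$, and hence $BL=0$. Taking $L$ as the first vector in the identities above, and using $BL=0$ and $P(L)=0$, we obtain the transport equations
\begin{equation}\label{eq:transport}
\begin{split}
(\nabla_LB)V&=-B\nabla_VL+P(V)L,\\
(\nabla_LP)(V)&=-P(\nabla_VL)+R(L,BV)+(\hL R)(L,V).
\end{split}
\end{equation}

Now let $*$ denote any combination, with constant coefficients, of tensor products and metric contractions. The Bianchi identities imply $\Box R=R*R+g*\nabla\nabla\Ric$. Wherever Eqs.~(\ref{eq:EM}) hold we therefore have
\begin{equation}
\begin{split}
\Box R&=R*R+\nabla F*\nabla F+F*\nabla\nabla F,\\
\Box F&=R*F,\qquad\qquad\Box\nabla F=R*\nabla F+\nabla R*F .
\end{split}
\end{equation}
Thus $\mathbf T=(R,F,\nabla F)$ satisfies $\Box\mathbf T=\mathbf T*\mathbf T+\mathbf T*\nabla\mathbf T$. Define
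\begin{equation}
u=\hL\mathbf T,\qquad z=(B,P,\nabla B,\nabla P).
\end{equation}
By (\ref{eq:comm}), $\hL\nabla\mathbf T=\nabla u+\ell(B,P)$ and $\hL\Box\mathbf T=\Box u+\ell(z)$. Applying $\hL$ to the equation for $\mathbf T$, and using (\ref{eq:transport}) together with its first derivative, we arrive at the closed system
\begin{equation}\label{eq:system}
\Box u=\ell(u,\nabla u,z),\qquad\nabla_Lz=\ell(u,\nabla u,z).
\end{equation}
We know that $z$ is flat. So is $u=\Lie_W\mathbf T+B\cdot\mathbf T$, because $\Lie_W\mathbf T$ is linear in $h$, $f$ and their derivatives.

It is shown in the Appendix that a flat solution of (\ref{eq:system}) on either side of $N$ vanishes near $N$ on that side. Where $B=0$, the endomorphism $\nabla W=A$ is skew-adjoint and $\hL=\Lie_W$. Hence, after decreasing $\epsilon$,
\begin{equation}\label{eq:local}
\Lie_Wg=0,\qquad\Lie_WF=0\qquad\text{on }\U^+_\epsilon\cup N .
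\end{equation}
The same holds on all of $\U_\epsilon$ if the field equations are satisfied on both sides of $N$. By (\ref{eq:XX}), $g(W,W)=2t+O(t^2)$.

\subsection{Extension to the Cauchy Development}
\label{sub:extension}

The continuation of $W$ to $D(S)$ is a standard argument (cf.\ \cite{MI83}). Choose $\Omega$ as in (\ref{eq:sandwich}). Let $Y$ be the solution on $D(S)$ of
\begin{equation}\label{eq:Y}
\Box Y^\alpha+R^\alpha{}_\beta Y^\beta=0
\end{equation}
that has the same Cauchy data as $W$ on a level set of $\tau$ in $\Omega$. It exists and is unique by the theory of linear wave equations on globally hyperbolic manifolds \cite[Chap.~3]{BGP}. Every Killing field solves (\ref{eq:Y}), so $Y=W$ on $\Omega\supset\U^+_{\epsilon'}$.

Now let $h=\Lie_Yg$ and $f=\Lie_YF$. Equation (\ref{eq:Y}) says that $\nabla^\alpha h_{\alpha\beta}=\frac12\nabla_\beta\tr h$, which reduces (\ref{eq:linE}) to $\Box h=\ell(h,f)$. Differentiating this gives $\Box\nabla h=\ell(h,\nabla h,f,\nabla f)$, while (\ref{eq:lind}) and (\ref{eq:linM}) give $\Box f=\ell(h,\nabla h,\nabla\nabla h,f)$. The triple $(h,\nabla h,f)$ thus solves a homogeneous linear system of wave equations. It vanishes on $\Omega$, and therefore on all of $D(S)$.

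Non-closed generators produce further symmetries, by the mechanism found in \cite{IM92}. By (\ref{eq:K}) the flow of $K$ preserves the Riemannian metric $g_0+\theta\otimes\theta$ on $N$. Its closure in the compact isometry group of this metric is a torus $G$, whose orbits are the closures of the generators. Let $G$ act on $\U_\epsilon=(-\epsilon,\epsilon)\times N$ through the second factor. The flow of $W$ is a dense subgroup, so $G$ preserves $g$ and $F$ wherever $W$ does. The vector fields that generate $G$ extend to $D(S)$ just as $W$ did. The extensions commute, since their commutators are Killing fields that vanish on an open set.

We have now proved the following.

\begin{theorem}\label{thm:two}
Let $(M,g)$ be a smooth spacetime of dimension $n+1\ge3$ obeying the null energy condition, and let $S$ be a partial Cauchy hypersurface whose future Cauchy horizon $N$ is non-empty and compact. Let $F$ be a smooth two-form on $M$, possibly zero, such that the Einstein-Maxwell equations (\ref{eq:EM}) hold on $D(S)$ with $\Lambda\le0$.

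Then $N$ is non-degenerate, and there is a smooth vector field $Y$ on $D(S)\cup N$ with $\Lie_Yg=0$ and $\Lie_YF=0$. On $N$ this field is nowhere zero, is tangent to the null generators and satisfies $\nabla_YY=-Y$. It is spacelike in $D(S)$ near $N$. If the field equations also hold on a full neighborhood of $N$, then $Y$ extends as a symmetry of $(g,F)$ across $N$, and it is timelike just beyond $N$.

The closure of each generator is a torus. If one of these tori has dimension $r$, then $Y$ belongs to an abelian algebra of symmetries of $(g,F)$ of dimension at least $r$. In particular, a single non-closed generator implies two independent, commuting Killing fields.

For $\Lambda>0$ the same conclusions hold whenever $N$ is non-degenerate.
\end{theorem}

If the field equations hold on all of $M$, the null energy condition is automatic. For cosmic censorship, the theorem says that a vacuum development with no Killing field cannot be bounded by a compact Cauchy horizon in any smooth extension that obeys the null energy condition, whether or not the extension is vacuum. The absence of Killing fields is known to be generic in several classes of initial data \cite{BCS}. Moreover, the hypothesis of non-degeneracy can now be deleted from the classification of compact Cauchy horizons in four-dimensional vacuum spacetimes \cite{BR}. This includes the statement that an ergodic horizon occurs only in the flat Kasner case, which was the other conjecture of \cite{MI20}.

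Two elementary examples mark the limits of these results. For $\Lambda>0$ and $n\ge3$, put $\lambda=2\Lambda/(n-1)$ and consider the Nariai metric
\begin{equation}
g=2\,dt\,dv+\lambda t^2dv^2+\frac{n-2}{\lambda}\,g_{\mathbf S^{n-1}},\qquad t\in\mathbb R,\quad v\in\mathbb R/\mathbb Z ,
\end{equation}
which has $\Ric=\lambda g$. We take $\nabla t$, whose squared norm is $-\lambda t^2$, to be future-directed. Then $S=\{t=1\}$ is acausal, $D^+(S)=\{0<t\le1\}$, and the compact horizon $\{t=0\}$ has $\nabla_{\partial_v}\partial_v=0$. So degenerate horizons exist for every $\Lambda>0$, and the strong energy condition in Theorem~\ref{thm:one} cannot be replaced by the null or the dominant one.

Secondly, it is essential that $N$ be a Cauchy horizon. The product of anti-de Sitter two-space with the hyperbolic plane,
\begin{equation}
g=2\,dt\,dv-t^2dv^2+y^{-2}(dx^2+dy^2),\qquad y>0,
\end{equation}
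is a vacuum solution with $\Lambda=-1$. Divide it by the translations of $(v,x)$ through the lattice $\{(i+j\sqrt2,\,i-j\sqrt2)\mid i,j\in\mathbb Z\}$ and by the isometry $(t,v,x,y)\mapsto(t/\beta,\beta v,x/\beta,y/\beta)$, where $\beta=3+2\sqrt2$. This isometry preserves the lattice, and $\{t=0\}$ becomes a compact, totally geodesic null hypersurface. (Its generators form the non-isometric flow on a hyperbolic torus bundle discussed in \cite{HM}.) The local Killing fields of the product form $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Those invariant under the lattice are spanned by $\partial_v$ and $\partial_x$, and the last isometry rescales these by $\beta^{\pm1}$. Hence no connected neighborhood of this hypersurface admits a non-zero Killing field.

The remaining case is that of degenerate compact Cauchy horizons with $\Lambda>0$. By Section~\ref{sec:long} these can occur only if $D^+(S)$ contains an observer of infinite proper lifetime. Whether they must always be Killing horizons, as the Nariai horizon is, we leave open.

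\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we show that flat solutions of (\ref{eq:system}) vanish near $N$. Unique continuation of this kind is due to Petersen \cite{Pet1,Pet2}. We give a direct multiplier proof, which uses only Eqs.~(\ref{eq:inverse}) and (\ref{eq:hess}) and treats the two sides together. Fix one side, $\U^+_\epsilon$ or $\U^-_\epsilon$. All integrals are taken over that side with the spacetime volume element. Norms $|\cdot|$ of tensors refer to an auxiliary Riemannian metric on $M$. Constants $C$, and those implied by $O(\cdot)$, do not depend on the parameter $\mu$.

We claim that, if $\epsilon$ is small, then
\begin{equation}\label{eq:carleman}
\mu\int|t|^{1-2\mu}\big(u^2+|du|^2\big)\le C\int|t|^{1-2\mu}(\Box u)^2
\end{equation}
for all $\mu\ge1$ and all flat real functions $u$ that vanish near $|t|=\epsilon$. Put $w=|t|^{-\mu}u$. This function is again flat, so no boundary terms arise below. We have
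\begin{equation}\label{eq:conj}
|t|^{-\mu}\Box u=\Box w+\frac{2\mu}t\,Zw+\Psi w,\qquad
\Psi=\mu(\mu-1)\frac q{t^2}+\mu\frac{\Box t}t .
\end{equation}
By (\ref{eq:hess}) there are smooth functions $r_1,r_2$, independent of $\mu$, such that
\begin{equation}\label{eq:Psi}
\Psi=-\frac{2\mu^2}t+\mu^2r_1+\mu r_2,\qquad\text{and also}\qquad\dv\Big(\frac Zt\Big)=\frac{\Box t}t-\frac q{t^2}=O(1).
\end{equation}

Let $\bar K=Z-qL$. By (\ref{eq:inverse}),
\[
\nabla w=(Lw)Z+(\bar Kw)L+\nabla^Ew ,
\]
where $\nabla^Ew$ lies in $E$. Define
\begin{equation}
\|dw\|^2=|t|(Lw)^2+|t|^{-1}(\bar Kw)^2+g(\nabla^Ew,\nabla^Ew).
\end{equation}
Since $Zw=\bar Kw+qLw$, this is comparable to $|t|^{-1}\big((Zw)^2+(\bar Kw)^2\big)+g(\nabla^Ew,\nabla^Ew)$. It also satisfies $|t|\,|dw|^2\le C\|dw\|^2$.

Let $\Pi=dt\otimes\theta+\theta\otimes dt-q\,\theta\otimes\theta$ be the part of $g$ along the plane of $L$ and $Z$. Then
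\begin{equation}\label{eq:Pi}
\Pi(\nabla w,\nabla w)=\frac{(Zw)^2-(\bar Kw)^2}q=\frac{(\bar Kw)^2-(Zw)^2}{2t}+O(t)\|dw\|^2 .
\end{equation}
By (\ref{eq:hess}) the tensor $H+\Pi$ is $O(t)$. Its $(Z,Z)$ component is smaller still. Indeed $q=-2t+t^2r_3$ with $r_3$ smooth, and $Zt=q$, so that $(H+\Pi)(Z,Z)=\frac12Zq+q=O(t^2)$. Inserting the decomposition of $\nabla w$, we conclude that
\begin{equation}\label{eq:HPi}
H(\nabla w,\nabla w)=-\Pi(\nabla w,\nabla w)+O(|t|^{1/2})\|dw\|^2 .
\end{equation}

Multiply (\ref{eq:conj}) by $Zw-cw$, where now $c=2$ on the side $t>0$ and $c=\frac12$ on the side $t<0$. Integration by parts gives
\begin{equation}
\begin{split}
\int\Box w\,(Zw-cw)&=\int\Big[-H(\nabla w,\nabla w)+\big(\tfrac12\Box t+c\big)g(\nabla w,\nabla w)\Big],\\
\int\frac{2\mu}tZw\,(Zw-cw)&=\int\Big[\frac{2\mu}t(Zw)^2+c\mu\dv\Big(\frac Zt\Big)w^2\Big],\\
\int\Psi w\,(Zw-cw)&=-\int\big[\tfrac12\dv(\Psi Z)+c\Psi\big]w^2 .
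\end{split}
\end{equation}
Adding these and using (\ref{eq:Psi}), (\ref{eq:Pi}) and (\ref{eq:HPi}), we find
\begin{equation}
\begin{split}
\int|t|^{-\mu}\Box u\,(Zw-cw)=\int\Big\{&\frac1t\Big[\Big(2\mu-\frac c2\Big)(Zw)^2+\frac c2(\bar Kw)^2+2c\mu^2w^2\Big]\\
&+(c-1)\,g(\nabla^Ew,\nabla^Ew)\\
&+O(|t|^{1/2})\|dw\|^2+O(\mu^2)w^2\Big\}.
\end{split}
\end{equation}
By our choice of $c$, all four of the explicit terms have the sign of $t$. For $\epsilon$ small, independently of $\mu$, they absorb the two error terms. Hence
\begin{equation}
\int\Big[\|dw\|^2+\frac{\mu(Zw)^2+\mu^2w^2}{|t|}\Big]\le C\int|t|^{-\mu}|\Box u|\,\big(|Zw|+|w|\big).
\end{equation}
The right side is at most $C\mu^{-1}\int|t|^{1-2\mu}(\Box u)^2+\frac\mu2\int|t|^{-1}\big((Zw)^2+w^2\big)$, and the second of these terms can be moved to the left. Since
\[
|t|^{1-2\mu}\big(u^2+|du|^2\big)\le C\big(\|dw\|^2+\mu^2|t|^{-1}w^2\big),
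\]
the claim (\ref{eq:carleman}) follows.

Next let $z$ be a flat function that vanishes near $|t|=\epsilon$. Along each integral curve of $L$, one integration by parts and the Cauchy-Schwarz inequality give Hardy's inequality, $\mu^2\int|t|^{-1-2\mu}z^2dt\le\int|t|^{1-2\mu}(Lz)^2dt$. The volume element is comparable to a product measure, so in particular
\begin{equation}\label{eq:hardy}
\mu\int|t|^{1-2\mu}z^2\le C\int|t|^{1-2\mu}(Lz)^2 .
\end{equation}

Finally, let $(u,z)$ be a flat solution of (\ref{eq:system}). Lower all indices, and replace each tensor by the list of its values on a finite set of smooth vector fields that span the tangent spaces over the closed collar. The resulting lists of functions are flat and satisfy
\begin{equation}\label{eq:ineq}
|\Box u|+|Lz|\le C\big(|u|+|du|+|z|\big).
\end{equation}
Let $\chi(t)$ be a smooth cutoff that equals $1$ for $|t|\le\epsilon/2$ and vanishes near $|t|=\epsilon$. Apply (\ref{eq:carleman}) to the components of $\chi u$ and (\ref{eq:hardy}) to those of $\chi z$, and add. For large $\mu$, (\ref{eq:ineq}) allows the part of the right side that comes from $|t|\le\epsilon/2$ to be absorbed on the left. What remains is
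\begin{equation}
\int_{|t|<\epsilon/2}|t|^{1-2\mu}\big(|u|^2+|z|^2\big)\le C\,(\epsilon/2)^{1-2\mu}.
\end{equation}
Letting $\mu\to\infty$, we conclude that $u=0$ and $z=0$ for $|t|<\epsilon/2$ on the chosen side.

\begin{thebibliography}{99}
\bibitem{MI83} V. Moncrief and J. Isenberg, Symmetries of cosmological Cauchy horizons, Commun. Math. Phys. \textbf{89} (1983) 387--413.
\bibitem{IM85} J. Isenberg and V. Moncrief, Symmetries of cosmological Cauchy horizons with exceptional orbits, J. Math. Phys. \textbf{26} (1985) 1024--1027.
\bibitem{MI20} V. Moncrief and J. Isenberg, Symmetries of cosmological Cauchy horizons with non-closed orbits, Commun. Math. Phys. \textbf{374} (2020) 145--186; arXiv:1807.10141.
\bibitem{Larsson} E. Larsson, Smoothness of compact horizons, Ann. Henri Poincar\'e \textbf{16} (2015) 2163--2214.
\bibitem{Min15} E. Minguzzi, Area theorem and smoothness of compact Cauchy horizons, Commun. Math. Phys. \textbf{339} (2015) 57--98.
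\bibitem{Pet1} O. L. Petersen, Wave equations with initial data on compact Cauchy horizons, Anal. PDE \textbf{14} (2021) 2363--2408.
\bibitem{PR} O. Petersen and I. R\'acz, Symmetries of vacuum spacetimes with a compact Cauchy horizon of constant non-zero surface gravity, Ann. Henri Poincar\'e \textbf{24} (2023) 3921--3943; arXiv:1809.02580.
\bibitem{Pet2} O. L. Petersen, Extension of Killing vector fields beyond compact Cauchy horizons, Adv. Math. \textbf{391} (2021) 107953; arXiv:1903.09135.
\bibitem{RB} M. Reiris and I. Bustamante, On the existence of Killing fields in smooth spacetimes with a compact Cauchy horizon, Class. Quantum Grav. \textbf{38} (2021) 075010; arXiv:2006.08934.
\bibitem{GM} S. Gurriaran and E. Minguzzi, Surface gravity of compact non-degenerate horizons under the dominant energy condition, Commun. Math. Phys. \textbf{395} (2022) 679--713; arXiv:2108.04056.
\bibitem{BR} I. Bustamante and M. Reiris, A classification theorem for compact Cauchy horizons in vacuum spacetimes, Gen. Relativ. Gravit. \textbf{53} (2021) 36.
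\bibitem{FRW} H. Friedrich, I. R\'acz and R. M. Wald, On the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon, Commun. Math. Phys. \textbf{204} (1999) 691--707.
\bibitem{Racz} I. R\'acz, On further generalization of the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon, Class. Quantum Grav. \textbf{17} (2000) 153--178.
\bibitem{HM} R. A. Hounnonkpe and E. Minguzzi, Compact Cauchy horizons admit constant surface gravity, arXiv:2506.20004.
\bibitem{HE} S. W. Hawking and G. F. R. Ellis, \textit{The Large Scale Structure of Space-Time}, Cambridge University Press, 1973.
\bibitem{Kras} S. Krasnikov, Yet another proof of Hawking and Ellis's Lemma 8.5.5, Class. Quantum Grav. \textbf{31} (2014) 227001.
\bibitem{Min14} E. Minguzzi, Completeness of Cauchy horizon generators, J. Math. Phys. \textbf{55} (2014) 082503.
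\bibitem{MinF} E. Minguzzi, Area theorem and regularity of compact Cauchy horizons in Finsler spacetimes, arXiv:2612.42649.
\bibitem{Yau} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, Indiana Univ. Math. J. \textbf{25} (1976) 659--670.
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. \textbf{17} (1982) 15--53.
\bibitem{MinV} E. Minguzzi, Volume and area theorems for cosmological spacetimes via the Cauchy Busemann function, arXiv:2611.38933.
\bibitem{GH} L. Garc\'ia-Heveling, Volume singularities in general relativity, arXiv:2305.16995.
\bibitem{IK} A. D. Ionescu and S. Klainerman, On the local extension of Killing vector-fields in Ricci flat manifolds, J. Amer. Math. Soc. \textbf{26} (2013) 563--593.
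\bibitem{Giorgi} E. Giorgi, On the local extension of Killing vector fields in electrovacuum spacetimes, Ann. Henri Poincar\'e \textbf{20} (2019) 2271--2293.
\bibitem{ONeill} B. O'Neill, \textit{Semi-Riemannian Geometry}, Academic Press, 1983.
\bibitem{BS} A. N. Bernal and M. S\'anchez, Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes, Commun. Math. Phys. \textbf{257} (2005) 43--50.
\bibitem{BEE} J. K. Beem, P. E. Ehrlich and K. L. Easley, \textit{Global Lorentzian Geometry}, 2nd ed., Marcel Dekker, 1996.
\bibitem{ES} P. E. Ehrlich and M. S\'anchez, Some semi-Riemannian volume comparison theorems, T\^ohoku Math. J. \textbf{52} (2000) 331--348.
\bibitem{BGP} C. B\"ar, N. Ginoux and F. Pf\"affle, \textit{Wave Equations on Lorentzian Manifolds and Quantization}, European Mathematical Society, 2007.
\bibitem{IM92} J. Isenberg and V. Moncrief, On spacetimes containing Killing vector fields with non-closed orbits, Class. Quantum Grav. \textbf{9} (1992) 1683--1691.
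\bibitem{BCS} R. Beig, P. T. Chru\'sciel and R. Schoen, KIDs are non-generic, Ann. Henri Poincar\'e \textbf{6} (2005) 155--194.
\end{thebibliography}

\end{document}
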